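\documentclass[12pt,leqno]{article}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\proof}{\noindent{\bf Proof.}\ \ }
\newcommand{\qed}{\mbox{}\nolinebreak\hfill\rule{2mm}{2mm}\par\medbreak}
\newcommand{\R}{{\bf R}}
\newcommand{\E}{{\bf E}}
\newcommand{\e}{\varepsilon}
\newcommand{\vr}{{\rm vr}}

\begin{document}
\title{Equilateral sets: selecting the active constraints}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that every $n$-dimensional normed space contains
$c\,n^{1/3}/\log n$ points at mutual distance one. The previous general bound
toward Petty's conjecture was $\exp(c\sqrt{\log n})$. The proof rests on a
selection principle for convex inequalities and on an entropy estimate for
configurations of diameter one. It also shows that every graph of polynomial
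size is a contact graph of translates of any given convex body. Separately, we
remove the logarithm from the theorem of Rudelson and Vershynin on cubes in
spaces with large volume ratio.
\end{abstract}

\section{Introduction}

This paper looks for a large regular simplex in an arbitrary finite
dimensional normed space, and for related configurations in which the
distances are prescribed exactly.

The local theory of Banach spaces has several ways to select a well placed
system of vectors in an arbitrary space $X$ of dimension $n$. The
Dvoretzky--Rogers lemma is one. R.~Vershynin \cite{V} showed that a large part
of any John decomposition is equivalent to an orthogonal basis, and applied
this to embeddings of $l_\infty^k$. The theorem of N.~Alon and V.~Milman
\cite{A-M} finds in $X$ an almost isometric copy of $l_2^k$ or of $l_\infty^k$
with $k\ge\exp(c\sqrt{\log n})$. All these results allow some distortion.
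Much less is known when none is allowed.

The basic question of this kind concerns the largest number $e(X)$ of points
of $X$ with all mutual distances equal. Petty's conjecture says that
$e(X)\ge n+1$. It was proved for $n\le3$ by C.~Petty \cite{Pe}, for $n=4$ by
V.~Makeev \cite{Ma}, and for $n=5$ in a recent preprint of K.~Yang \cite{Y}.
P.~Brass \cite{Br} and B.~Dekster \cite{D} proved it for spaces within
distance $1+1/n$ of $l_2^n$. For general spaces, the best estimate we know of
in the literature is
$$
e(X)\ge\exp(c\sqrt{\log n}),
$$
due to K.~Swanepoel and R.~Villa \cite{S-V}. It is derived from the
Alon--Milman theorem. That route cannot give more, because the Alon--Milman
theorem is sharp for $l_p^n$ with $p=\sqrt{\log n}$.

We prove that in every $n$-dimensional normed space
$$
e(X)\ \ge\ c\,\frac{n^{1/3}}{\log n}.
$$
Up to the logarithm, this is the bound obtained in \cite{S-V} for spaces
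within distance $3/2$ of $l_2^n$. The linear bound conjectured by Petty is not
reached here.

The proof does not pass to a subspace. The $m$-tuples of diameter at most one
in a fixed convex body form a convex body, and we need a point of it at which
many of the inequalities $\|x_i-x_j\|\le1$ become equalities. Two facts
produce such a point.
\begin{itemize}
\item A convex body cut out by $M$ inequalities has a point such that all the
inequalities which are strict there can be dropped together at a small cost in
volume. The cost is at most polynomial per inequality.
\item For a suitable ambient body, dropping the inequalities on $k$ disjoint
pairs multiplies the volume by at least $\exp(cn/(k\log^2k))$.
\end{itemize}

Several ingredients come from earlier work. Brouwer's theorem was used to
correct distances in \cite{Br} and \cite{S-V}. Averaging triangular maps is
Knothe's method for the Brunn--Minkowski inequality \cite{Kn}. The sharp Young
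inequality was applied to distances in normed spaces by J.~Arias-de-Reyna,
K.~Ball and R.~Villa \cite{A-B-V}, who found exponentially large {\em almost}
equilateral sets. The uniform measure on a convex body of contractions is the
model used by B.~Klartag and S.~Moshe \cite{K-M} for Dvoretzky's theorem.

The same two facts show that every metric space with about $n^{1/4}$ points
which is close enough to an equilateral one embeds isometrically into $X$.
Hence every graph of that size is a contact graph of translates of any convex
body in $\R^n$.

Our last result is independent of the others and concerns the cube.
Vershynin \cite{V}, refining a theorem of M.~Rudelson \cite{R}, showed that a
space with volume ratio at least $a\sqrt n$ contains $l_\infty^m$,
$m\ge c(a)\sqrt n$, with distortion $C(a)\log n$. We show that the distortion
can be taken independent of $n$.

The tools are collected in \S\ref{SecPrelim}. In \S\ref{SecMain} we state the
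two facts and deduce the main theorem from them. They are proved in
\S\ref{SecActive} and \S\ref{SecConf}. Contact graphs are treated in
\S\ref{SecContact}, and the cube in \S\ref{SecCube}.

\section{Preliminaries}\label{SecPrelim}

The letters $c,C$ stand for positive absolute constants, not necessarily the
same at each occurrence. Throughout, $X=(\R^n,\|\cdot\|)$ has unit ball $B$.
A convex body is a compact convex set with nonempty interior. We write $|A|$
for the volume of $A$, or for its cardinality if $A$ is finite.

Let $K,K'$ be convex bodies in $\R^D$. The {\em Knothe map}
$T:{\rm int}\,K\to K'$ matches the successive conditional distribution
functions of the uniform measures on $K$ and $K'$ \cite{Kn}. It is continuous,
and its coordinate $T^i$ depends only on $x_1,\dots,x_i$. The derivatives
$\partial_iT^i$ are positive and continuous, and
$\prod_i\partial_iT^i=|K'|/|K|$.

\begin{lemma}\label{knothe}
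Let $T$ be a convex combination of the Knothe maps from $K$ to finitely many
convex bodies, each of volume at least $\Lambda|K|$. Then
$|T^{-1}(A)|\le|A|/\Lambda$ for every Borel set $A$.
\end{lemma}

\proof
The map $T$ is again triangular. The arithmetic--geometric mean inequality,
applied to each $\partial_iT^i$, gives $\prod_i\partial_iT^i\ge\Lambda$.
Changing variables successively in $x_D,x_{D-1},\dots,x_1$, we get
$\int_K{\bf 1}_A(Tx)\prod_i\partial_iT^i\,dx\le|A|$.
\qed

The entropy of a random vector $W$ with density $f$ is $h(W)=-\E\log f(W)$.
We use the chain rule, the invariance of $h$ under volume preserving linear
maps, the fact that conditioning does not increase entropy, and the bound
$h(W)\le\log|A|$ when $W$ takes values in $A$. All densities below arise from
the uniform measure on a convex body by linear maps and conditioning. They are
therefore compactly supported and, by Pr\'ekopa's theorem, log-concave. In
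particular all entropies are finite.

\begin{theorem}\label{varent} (V.~H.~Nguyen, L.~Wang; see \cite{F-M-W}).
If $W$ has a log-concave density $f$ on $\R^D$, then
${\rm Var}(\log f(W))\le D$.
\end{theorem}

The next lemma is the entropy form of the sharp Young inequality, compare
\cite{C-C}. It is the case of the Brascamp--Lieb inequality given by the John
decomposition of the regular hexagon.

\begin{lemma}\label{young}
For random vectors $U,V$ in $\R^n$ with a joint density as above,
$$
h(U,V)\le\frac23\big(h(U)+h(V)+h(U-V)\big)-\frac n2\log\frac43.
$$
\end{lemma}

\proof
Let $f_1,f_2,f_3$ be the densities of $U,V,U-V$, and let $f$ be the joint
density. Put $w(u,v)=(f_1(u)f_2(v)f_3(u-v))^{2/3}$. Young's inequality with the
sharp constant \cite{Be,B-L} says that $\iint w\le(\sqrt3/2)^n$. By Jensen's
inequality, $\E\log(w/f)(U,V)\le n\log(\sqrt3/2)$, which is the claim.
\qed

\section{The main result}\label{SecMain}

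\begin{theorem}\label{main}
Every real normed space of dimension $n\ge2$ contains at least
$c\,n^{1/3}/\log n$ points whose mutual distances are all equal to $1$.
\end{theorem}

The first ingredient is the selection principle.

\begin{theorem}\label{select}
Let $Q\subset\R^D$ be a convex body, and let
$\phi_1,\dots,\phi_M:Q\to[0,2]$ be continuous convex functions with a common
zero. For $F\subset\{1,\dots,M\}$ put
$$
K_F=\{y\in Q:\ \phi_i(y)\le1\ \mbox{ for all } i\notin F\},
\qquad K=K_\emptyset.
$$
Then there is a point $y\in K$ such that the set $F=\{i:\phi_i(y)<1\}$
satisfies
$$
|K_F|\le(15MD^2)^M\,|K|.
$$
\end{theorem}

For the second ingredient, let $L\subset\R^n$ be a convex body and let
$m\ge2r\ge0$. Denote by $C_{m,r}(L)$ the set of all $(x_1,\dots,x_m)\in L^m$
such that $\|x_i-x_j\|\le1$ for every pair $\{i,j\}$ other than
$$
\{1,2\},\ \{3,4\},\ \dots,\ \{2r-1,2r\}.
$$
This is a convex body in $\R^{nm}$. If $m\ge3$, the exceptional pairs are at
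distance at most $2$ by the triangle inequality. Put
$$
v_{m,r}(L)=\log|C_{m,r}(L)|,\qquad C_m=C_{m,0},\qquad v_m=v_{m,0}.
$$
With an integer $k\ge1$ we associate the numbers
\begin{equation}\label{JN}
J=\lceil3k\log(200k)\rceil+1,\qquad N=3J.
\end{equation}

\begin{theorem}\label{gain}
Suppose that $k^2N\le10^{-7}n$. Then there are a convex body $L\subset\R^n$
and an integer $m$ with $3k\le m\le N$ such that
$$
v_{m,k}(L)-v_m(L)\ \ge\ \frac{nk}{25N^2}.
$$
\end{theorem}

\noindent{\bf Proof of Theorem \ref{main}.}\ \
Let $k=\lfloor c\,n^{1/3}/\log n\rfloor$. We may assume that $k\ge1$. Since
$N\le Ck\log n$, for $c$ small enough we have
\begin{equation}\label{choice}
k^2N\le10^{-7}n\qquad\mbox{and}\qquad\frac{nk}{25N^2}>41k^2\log n.
\end{equation}
Take $L$ and $m$ from Theorem \ref{gain}. Let $Q$ consist of all $x\in L^m$
with $\|x_i-x_j\|\le2$ for $i<j\le3k$ and $\|x_i-x_j\|\le1$ for the other
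pairs. Apply Theorem \ref{select} to the functions
$$
\phi_{ij}(x)=\|x_i-x_j\|,\qquad i<j\le3k,
$$
which vanish on constant tuples. Here $K=C_m(L)$,
$M\le\frac92k^2\le n$ and $D=nm\le n^2$. Thus $15MD^2\le n^9$.

We obtain a point $y\in C_m(L)$ such that the graph
$$
F=\big\{\{i,j\}:\ i<j\le3k,\ \|y_i-y_j\|<1\big\}
$$
satisfies $\log|K_F|\le v_m(L)+41k^2\log n$.

Suppose that $F$ has $k$ disjoint edges. Then $K_F$ contains a copy of
$C_{m,k}(L)$ with the points permuted. So
$v_{m,k}(L)-v_m(L)\le41k^2\log n$, which contradicts Theorem \ref{gain} and
(\ref{choice}).

Hence a maximal matching in $F$ covers at most $2k-2$ of the $3k$ vertices.
The remaining vertices, at least $k+2$ in number, span no edge of $F$. The
corresponding points $y_i$ are at mutual distance $1$.
\qed

\section{Active constraints}                                   \label{SecActive}

In this section we prove Theorem \ref{select}. We move one point of $K$ by a
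family of transports indexed by a cube, and choose the parameter by Brouwer's
theorem.

Let $z$ be the common zero of the functions $\phi_i$. By convexity,
$\frac12(Q+z)\subset K$. So all the sets $K_F$ are convex bodies, and
$Q-Q\subset2(K-K)$. Let $K_0$ be the translate of $K$ with centroid at the
origin. By the classical inclusion $-K_0\subset DK_0$,
\begin{equation}\label{QQ}
Q-Q\subset2(D+1)K_0.
\end{equation}

Let $T_F$ be the Knothe map from $K$ to $K_F$. For $s\in[0,1]^M$ define
$$
T_s=\int_0^1T_{\{i\,:\,s_i>t\}}\,dt,\qquad F(s)=\{i:\ s_i=1\}.
$$
This interpolation is the Lov\'asz extension \cite{Lo}. Each $T_s$ is a convex
combination of the maps $T_F$, so it takes values in $Q$. For
$x\in{\rm int}\,K$ it has the following properties.
\begin{itemize}
\item[(a)] $\phi_i(T_sx)\le1+s_i$. Indeed, $\phi_i$ is convex, and its value at
the integrand is at most $1$ for $t\ge s_i$ and at most $2$ otherwise.
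\item[(b)] $T_{s'}x-T_sx\in\|s'-s\|_1\,(Q-Q)$. Indeed, the two integrands differ
on a set of measure at most $\|s'-s\|_1$.
\item[(c)] $|T_s^{-1}(A)|\le|A|\,|K|/|K_{F(s)}|$ for every Borel set $A$. This
follows from Lemma \ref{knothe}, since $\{i:s_i>t\}\supset F(s)$ for $t<1$.
\end{itemize}

Put $q=2MD(D+1)$ and consider the grid $S=\{0,\frac1q,\dots,1\}^M$. It has at
most $(5MD^2)^M$ points. Let
$$
\Lambda=3(5MD^2)^M,\qquad K'=K+\frac1DK_0,
$$
so that $|K'|=(1+1/D)^D|K|<3|K|$. Call a point $s\in S$ {\em heavy} if
$|K_{F(s)}|>\Lambda|K|$. By (c), the union of the sets $T_s^{-1}(K')$ over all
heavy $s$ has volume at most $|S|\,|K'|/\Lambda<|K|$. So we can fix
$x\in{\rm int}\,K$ such that
\begin{equation}\label{seed}
T_sx\notin K'\qquad\mbox{for every heavy } s\in S.
\end{equation}

Define $\Psi$ on $[0,1]^M$ by
$$
\Psi(s)_i=\min\{1,\ s_i+1-\phi_i(T_sx)\}.
$$
By (a) it maps the cube into itself, and by (b) it is continuous. Let $s$ be a
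fixed point of $\Psi$, and put $y=T_sx$. If $s_i<1$ then $\phi_i(y)=1$. If
$s_i=1$ then $\phi_i(y)\le1$. Therefore $y\in K$, and the set
$F=\{i:\phi_i(y)<1\}$ is contained in $F(s)$.

Round each coordinate of $s$ upward to get $s'\in S$. Then $F\subset F(s')$
and $\|s'-s\|_1\le M/q$. By (b) and (\ref{QQ}),
$$
T_{s'}x\in y+\frac{2M(D+1)}{q}K_0\subset K'.
$$
By (\ref{seed}), the point $s'$ is not heavy. Hence
$|K_F|\le|K_{F(s')}|\le\Lambda|K|\le(15MD^2)^M|K|$.
\qed

\section{Configurations of diameter one}                        \label{SecConf}

Here we prove Theorem \ref{gain}. Fix $k$, and let $J,N$ be as in (\ref{JN}).
Define
\begin{eqnarray*}
\Delta&=&\sup\{v_{m,k}(L)-v_m(L):\ 3k\le m\le N,\ L\mbox{ a convex body}\},\\
a&=&\sup\{v_N(L)-v_{N-1}(L):\ L\mbox{ a convex body}\}.
\end{eqnarray*}
It suffices to show that $\Delta\ge nk/(20N^2)$, and we may assume that
$\Delta$ is finite. The last point of a configuration lies in $x_1+B$, and
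$C_m(\frac12B)=(\frac12B)^m$. Therefore
\begin{equation}\label{abounds}
\log|B|-n\log2\le a\le\log|B|.
\end{equation}

The plan is as follows. If $\Delta$ is small, then $v_m$ is almost convex in
$m$. This forces the entropy of a random configuration to become almost linear
in the number of points. But modulo translations that entropy is always
strictly concave.

\begin{lemma}\label{convex}
For every convex body $L$ and $3k\le m\le N$,
$$
v_m(L)\le3k\log|L|+(m-3k)a+\frac{2N^2\Delta}{k}.
$$
\end{lemma}

\proof
Let $0\le r<k$. For $x\in C_{m-2,r}(L)$ put $L(x)=L\cap\bigcap_i(x_i+B)$.
After relabeling the points,
$$
|C_{m-1,r}(L)|=\int_{C_{m-2,r}(L)}|L(x)|\,dx,\qquad
|C_{m,r+1}(L)|=\int_{C_{m-2,r}(L)}|L(x)|^2\,dx.
$$
The Cauchy--Schwarz inequality gives
\begin{equation}\label{CS}
2v_{m-1,r}-v_{m-2,r}-v_{m,r}\le v_{m,r+1}-v_{m,r}.
\end{equation}
Let $\bar v_m=\frac1k\sum_{r=0}^{k-1}v_{m,r}$. When (\ref{CS}) is averaged over
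$r$, the right side telescopes. We get
$$
\bar v_{m-1}-\bar v_{m-2}\le\bar v_m-\bar v_{m-1}+\Delta/k,
\qquad 3k\le m\le N.
$$
In the same range $v_m\le\bar v_m\le v_m+\Delta$, because $v_{m,r}$ increases
with $r$. In particular $\bar v_N-\bar v_{N-1}\le a+\Delta$. So for
$3k<m\le N$,
$$
\bar v_m-\bar v_{m-1}\le a+\Delta+N\Delta/k\le a+2N\Delta/k.
$$
Sum these inequalities, and use $v_m\le\bar v_m$ and
$\bar v_{3k}\le3k\log|L|$.
\qed

The lemma passes from bodies to measures by means of level sets.

\begin{lemma}\label{measure}
Let $3k\le m\le N$, and let $W=(W_1,\dots,W_m)$ have a compactly supported
log-concave density on $(\R^n)^m$. Suppose that the $W_i$ are identically
distributed and that $\|W_i-W_j\|\le1$ almost surely for all $i,j$. Then
$$
h(W)\le3k\,h(W_1)+(m-3k)a+\frac{2N^2\Delta}{k}+10k\sqrt{Nn}.
$$
\end{lemma}

\proof
Let $f$ and $g$ be the upper semicontinuous densities of $W_1$ and $W$. Put
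$t=2\sqrt{mn}$ and
$$
L=\{x:\ f(x)\ge e^{-h(W_1)-t}\}.
$$
This set is compact and convex, and $\log|L|\le h(W_1)+t$. By Theorem
\ref{varent} and Chebyshev's inequality, each $W_i$ lies outside $L$ with
probability at most $n/t^2=1/(4m)$. So $L$ is a convex body, and
$W\in C_m(L)$ with probability at least $3/4$.

In the same way, $g(W)\le e^{-h(W)+t}$ with probability at least
$1-mn/t^2=3/4$. Both events occur with probability at least $1/2$, and so
$$
\frac12\le|C_m(L)|\,e^{-h(W)+t}.
$$
Now apply Lemma \ref{convex}, noting that $(3k+1)t+\log2\le10k\sqrt{Nn}$.
\qed

Choose a convex body $L$ with $v_N(L)-v_{N-1}(L)\ge a-1$, and let
$(Y_1,\dots,Y_N)$ be uniformly distributed in $C_N(L)$. This sequence is
exchangeable. Its entropies modulo translations are
$$
H_1=0,\qquad H_j=h(Y_2-Y_1,\dots,Y_j-Y_1),\quad 2\le j\le N.
$$
The following lemma uses only exchangeability.

\begin{lemma}\label{concave}
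$\ 2H_{2J}-H_J-H_{3J}\ge\frac n2\log\frac43$.
\end{lemma}

\proof
Split $Y_1,\dots,Y_{3J}$ into three consecutive blocks of length $J$. Let
$P_\nu$ be the first point of block $\nu$, and let $S_\nu$ be the list of the
differences between the other points of this block and $P_\nu$. Put
$$
S=(S_1,S_2,S_3),\qquad U=P_2-P_1,\qquad V=P_3-P_1.
$$
After volume preserving linear changes of variables,
$$
H_J=h(S_1),\qquad H_{2J}=h(S_1,S_2,U),\qquad H_{3J}=h(S,U,V).
$$
Since conditioning does not increase entropy,
\begin{eqnarray*}
H_{2J}-H_J&=&h(S_2|S_1)+h(U|S_1,S_2)\ \ge\ h(S_2|S_1)+h(U|S),\\
H_{3J}-H_{2J}&=&h(S_3|S_1,S_2,U)+h(V|S,U)\ \le\ h(S_3|S_1)+h(V|S,U).
\end{eqnarray*}
Permuting the blocks shows that $h(S_2|S_1)=h(S_3|S_1)$, and that
$$
h(U|S)=h(V|S)=h(U-V|S).
$$
Subtracting the two estimates, we obtain
$$
2H_{2J}-H_J-H_{3J}\ge h(U|S)-h(V|S,U)=2h(U|S)-h(U,V|S).
$$
By Lemma \ref{young}, applied conditionally on $S$, the last expression is at
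least $\frac n2\log\frac43$.
\qed

\noindent{\bf Proof of Theorem \ref{gain}.}\ \
For $1\le j<N$ put
$$
d_j=H_{j+1}-H_j=h(Y_{j+1}-Y_1\,|\,Y_2-Y_1,\dots,Y_j-Y_1).
$$
By exchangeability, $d_j$ is nonincreasing in $j$. Since
$(Y_1,\dots,Y_{N-1})$ takes values in $C_{N-1}(L)$,
$$
d_{N-1}\ge h(Y_N\,|\,Y_1,\dots,Y_{N-1})\ge v_N(L)-v_{N-1}(L)\ge a-1.
$$
Also $d_1\le\log|B|\le a+n\log2$ by (\ref{abounds}). Thus the numbers
$g_j=d_j-a+1$ satisfy
$$
2n\ge g_1\ge g_2\ge\dots\ge g_{N-1}\ge0.
$$
Put
$$
G_j=\sum_{i=j}^{N-1}g_i,\qquad
R=\frac{2N^2\Delta}{k}+10k\sqrt{Nn}+N.
$$
We claim that
\begin{equation}\label{tail}
G_j\le3k\,g_j+R,\qquad 1\le j<N.
\end{equation}

Let $m=N-j$. If $m\le3k$, the claim follows from the monotonicity of $g_i$.
Otherwise consider the conditional law of $(Y_{j+1}-Y_1,\dots,Y_N-Y_1)$ given
$(Y_2-Y_1,\dots,Y_j-Y_1)$. It is almost surely log-concave, exchangeable, and
supported on tuples of diameter at most one. Apply Lemma \ref{measure} to it
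and take expectations:
$$
\sum_{i=j}^{N-1}d_i\le3k\,d_j+(m-3k)a+\frac{2N^2\Delta}{k}+10k\sqrt{Nn}.
$$
Subtracting $m(a-1)$ from both sides proves (\ref{tail}).

It follows from (\ref{tail}) that $G_1-R\le6kn$ and
$$
G_{j+1}-R=G_j-R-g_j\le\Big(1-\frac1{3k}\Big)(G_j-R).
$$
By the choice of $J$,
$$
G_J\le R+6kn\,e^{-(J-1)/3k}\le R+0.03\,n.
$$
On the other hand, Lemma \ref{concave} gives
$$
0.14\,n\le2H_{2J}-H_J-H_{3J}
=\sum_{i=J}^{2J-1}g_i-\sum_{i=2J}^{3J-1}g_i\le G_J.
$$
Hence $R\ge0.11\,n$. The assumption $k^2N\le10^{-7}n$ implies that
$10k\sqrt{Nn}+N\le0.01\,n$. So $2N^2\Delta/k\ge0.1\,n$, that is,
$\Delta\ge nk/(20N^2)$.
\qed

\section{Contact graphs}                                      \label{SecContact}

With fewer points, the distances can be prescribed individually.

\begin{theorem}\label{metric}
Let $2\le k\le c\,n^{1/4}/\log^{3/4}n$. Every $k$-point metric space whose
nonzero distances lie in $[1,\,1+c(k\log k)^{-3}]$ embeds isometrically into
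every $n$-dimensional normed space.
\end{theorem}

\proof
For $c$ small enough, Theorem \ref{gain} applies and the distances $\rho_{ij}$
lie in $[1,1+\e]$, where $\e=1/(50N^3)$. Take $L$ and $m$ from that theorem.
There is an $r<k$ with
$$
v_{m,r+1}(L)-v_{m,r}(L)\ge\frac n{25N^2}.
$$
Label the metric space by the last $k$ indices in $\{1,\dots,m\}$. They all
exceed $2r$. Define $Q$ like $C_{m,r}(L)$, except that distances up to $2$ are
allowed between the last $k$ points. Apply Theorem \ref{select} to the
functions $\|x_i-x_j\|/\rho_{ij}$ on these pairs. Let $y$ and $F$ be its output.

The homothety with ratio $1/(1+\e)$ centered at a constant tuple in $L^m$ maps
$K$ into $C_{m,r}(L)$. So $\log|K|\le v_{m,r}(L)+\e nN$. If $F$ is nonempty,
then $K_F$ contains a permuted copy of $C_{m,r+1}(L)$. In that case
$$
\frac n{50N^2}\le\log\frac{|K_F|}{|K|}\le5k^2\log n,
$$
which is false for small $c$. So $F$ is empty, and $\|y_i-y_j\|=\rho_{ij}$ for
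all pairs among the last $k$ indices.
\qed

The {\em contact graph} of a family of convex bodies with disjoint interiors
joins two bodies when they intersect.

\begin{corollary}
Let $A$ be a convex body in $\R^n$, $n\ge2$, not necessarily symmetric. Then

(i) there are $c\,n^{1/3}/\log n$ pairwise touching translates of $A$;

(ii) every graph with at most $c\,n^{1/4}/\log^{3/4}n$ vertices is the contact
graph of a packing of translates of $A$.
\end{corollary}

\proof
Use the norm with unit ball $A-A$. The bodies $A+x$ and $A+y$ touch if
$\|x-y\|=1$, and are disjoint if $\|x-y\|>1$. So (i) is Theorem \ref{main}.
For (ii), apply Theorem \ref{metric} with distance $1$ on the edges and a
slightly larger distance on the other pairs.
\qed

\section{Cubes in spaces with large volume ratio}                \label{SecCube}

The volume ratio is $\vr(X)=(|B|/|{\cal E}|)^{1/n}$, where ${\cal E}$ is the
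ellipsoid of maximal volume in $B$. The following theorem removes the factor
$\log n$ from the distortion in \cite[Theorem 6.7]{V}.

\begin{theorem}\label{cube}
If $\vr(X)\ge a\sqrt n$, then $X$ has a subspace of dimension
$m\ge c(a)\sqrt n$ which is $C(a)$-isomorphic to $l_\infty^m$.
\end{theorem}

We use two selection theorems. Below, $\e_j$ are independent random signs.

\begin{theorem}\label{contact} (R.~Vershynin, \cite[Corollary 5.5]{V}).
Suppose ${\cal E}$ is the Euclidean unit ball. Then there are
$q=\lceil n/2\rceil$ vectors $u_j$ with $\|u_j\|=\|u_j\|_2=\|u_j\|_*=1$ such
that $\|\sum t_ju_j\|_2\ge c\,(\sum t_j^2)^{1/2}$ for all scalars $t_j$.
\end{theorem}

\begin{theorem}\label{tal} (M.~Talagrand, \cite{T}).
Let $x_1,\dots,x_l$ have norm at least $1$, and suppose that
$\|\sum\pm x_j\|\le\omega$ for all signs. Then there is a set $\sigma$ of at
least $cl/\omega$ indices such that for all scalars $t_j$
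$$
\frac12\max_{j\in\sigma}|t_j|\le\Big\|\sum_{j\in\sigma}t_jx_j\Big\|
\le\omega\max_{j\in\sigma}|t_j|.
$$
\end{theorem}

\noindent{\bf Proof of Theorem \ref{cube}.}\ \
We may assume that $a\le1$, that $n$ is large in terms of $a$, and that
${\cal E}$ is the Euclidean unit ball. Then
$\|x\|\le\|x\|_2\le\sqrt n\,\|x\|$ and $|B|\ge(ca)^n$. Take $u_1,\dots,u_q$ from
Theorem \ref{contact}, and let $P$ be the orthogonal projection onto their span.

Each fiber of $P$ in $B$ lies in an $(n-q)$-dimensional ball of radius
$\sqrt n$, whose volume is at most $C^n$. Hence $|PB|^{1/q}\ge ca^2$. Let $g_j$
be independent standard Gaussians. The covariance of $\sum g_ju_j$ dominates
$c^2P$, so Urysohn's inequality (see \cite{Pi}) gives
$\E\|\sum g_ju_j\|_*\ge ca^2q$. By truncation and the contraction principle,
$$
\E\Big\|\sum g_ju_j\Big\|_*\le
t\,\E\Big\|\sum\e_ju_j\Big\|_*+q\,\E|g_1|{\bf 1}_{\{|g_1|>t\}}.
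$$
Taking $t$ large in terms of $a$, we get $\E\|\sum\e_ju_j\|_*\ge bq$ with
$b=b(a)>0$.

Choose an odd map $\Phi:\{-1,1\}^q\to B$ such that
$\langle\Phi(\e),\sum\e_ju_j\rangle=\|\sum\e_ju_j\|_*$. In its Walsh expansion
$\Phi=\sum_A\Phi_A\prod_{j\in A}\e_j$, only sets $A$ of odd size occur. Put
$w_j=\Phi_{\{j\}}$. Then $\|w_j\|\le1$ and $\sum\langle w_j,u_j\rangle\ge bq$.
Therefore the set $\tau=\{j:\|w_j\|\ge b/2\}$ has at least $bq/2$ elements.

We now suppress the higher Walsh coefficients, in the spirit of Pisier's
estimate of the Rademacher projection \cite{Pi}. Let $I\subset\{1,\dots,q\}$
contain each index independently with probability $p=n^{-1/2}$. Averaging
$\Phi$ over the signs outside $I$ gives a function with values in $B$, of the
form $\sum_{j\in I}\e_jw_j+R_I(\e)$. By Parseval's identity,
$$
\E_I\E_\e\|R_I\|_2^2=\sum_{|A|\ge3}p^{|A|}\|\Phi_A\|_2^2\le p^3n\le1.
$$
Consequently $\E_I\E_\e\|\sum_{j\in I}\e_jw_j\|\le2$.

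If $\|x^*\|_*\le1$, then $\sum_jx^*(w_j)^2\le\E\,x^*(\Phi)^2\le1$, and so
$\sum_j|x^*(w_j)|\le\sqrt n$. Put
$$
\omega_I=\max_\pm\Big\|\sum_{j\in I}\pm w_j\Big\|
=\sup_{\|x^*\|_*\le1}\sum_{j\in I}|x^*(w_j)|.
$$
Symmetrization and the comparison theorem for Rademacher processes
\cite[Lemma 6.3 and Theorem 4.12]{L-T} give
$$
\E\,\omega_I\le p\sqrt n+4\,\E_I\E_\e\Big\|\sum_{j\in I}\e_jw_j\Big\|\le9.
$$
By Markov's and Chebyshev's inequalities, some $I$ satisfies both
$\omega_I\le36$ and $|I\cap\tau|\ge b\sqrt n/8$. Apply Theorem \ref{tal} to the
vectors $(2/b)w_j$, $j\in I\cap\tau$, with $\omega=72/b$. It gives a subspace of
dimension $m\ge cb^2\sqrt n$ which is $(144/b)$-isomorphic to $l_\infty^m$.
\qed

\end{document}
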